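\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Leb}{\mathcal L}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dH}{\dim_{\rm H}}
\newcommand{\dP}{\dim_{\rm P}}
\newcommand{\lloc}{\underline{\dim}_{\rm loc}}
\newcommand{\uloc}{\overline{\dim}_{\rm loc}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title[Typical self-affine sets without a norm condition]{Dimensions of projected sets and measures on typical self-affine sets without a norm condition}
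\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A80, 28A78, 37C45, 42B25}
\keywords{Self-affine sets, coding maps, typical translations, local dimensions, Kakeya estimates}

\begin{abstract}
Let $\pi^\ba$ be the coding map of an affine iterated function system $\{T_ix+a_i\}_{i=1}^m$ on $\R^d$. For almost every $\ba=(a_1,\dots,a_m)$, Feng, Lo and Ma determined the dimensions of the images of arbitrary measures and analytic sets under $\pi^\ba$, assuming that $\|T_i\|<1/2$. We remove this assumption in the plane. For all contracting matrices we give formulas for the local, Hausdorff, packing and box-counting dimensions, which are upper bounds for every $\ba$ and are attained for almost every $\ba$. In every $\R^d$ the formula for the Hausdorff dimension holds up to the value $2$, and $2$ cannot be increased. Above this value, the assertion that typical translations maximise the dimension follows from the Kakeya maximal conjecture in $\R^{d+1}$ and implies the Kakeya set conjecture there. The proofs rest on the three-dimensional Kakeya estimate of Wang and Zahl.
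\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the images of arbitrary sets and measures under the coding map of an affine iterated function system (IFS) with fixed linear parts and typical translations. Our aim is to dispense with the usual smallness assumption on the linear parts.

Fix invertible real $d\times d$ matrices $T_1,\dots,T_m$ with $\alpha_+:=\max_i\|T_i\|<1$. Let $\Sigma=\{1,\dots,m\}^\N$, and let $\mathcal P(\Sigma)$ be the set of Borel probability measures on $\Sigma$. For $x,y\in\Sigma$ we write $x|k=x_1\cdots x_k$ and $T_{x|k}=T_{x_1}\cdots T_{x_k}$, and we let $x\wedge y$ be the longest common prefix. The {\it coding map} of the IFS $\{T_iz+a_i\}_{i=1}^m$ is
$$
\pi^\ba x=\sum_{k\ge1}T_{x|k-1}a_{x_k},\qquad \ba=(a_1,\dots,a_m)\in\R^{md}.
$$
The lower and upper {\it local dimensions} $\lloc(\eta,z)$ and $\uloc(\eta,z)$ of a measure $\eta$ are the lower and upper limits of $\log\eta(B(z,r))/\log r$ as $r\to0$. Their essential infima and suprema are the lower and upper Hausdorff and packing dimensions of $\eta$. For the dimensions of sets see \cite{Mat}. ``Almost every $\ba$'' always refers to Lebesgue measure.

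Falconer \cite{Fal} computed the dimension of the attractor $\pi^\ba(\Sigma)$ for almost every $\ba$ when $\alpha_+<1/3$, and Solomyak \cite{Sol} replaced $1/3$ by $1/2$. Ergodic measures were treated in \cite{JPS}, and compact subsets of $\Sigma$ in \cite{JJKKSS}. Feng, Lo and Ma \cite[Theorems 1.1 and 1.4]{FLM} then settled the general case under the same assumption. For every $\mu\in\mathcal P(\Sigma)$ and every analytic $E\subset\Sigma$, they gave upper bounds for the dimensions of $\pi^\ba_*\mu$ and $\pi^\ba(E)$ that hold for all $\ba$ and are attained for almost all $\ba$. Their work has been extended to intermediate dimensions \cite{ZF} and to orthogonal projections \cite{FX}. These results rest on a transversality estimate, which is available when $\|T_i\|+\|T_j\|<1$ for $i\ne j$; see \cite{BSS} and \cite[Section 10]{FLM}.

As soon as norms above $1/2$ are allowed, the formulas can fail for almost every $\ba$; see \cite{PU,Edg,Sol} and the survey of examples in \cite{Mor}. For attractors and self-affine measures, the formulas have been recovered under irreducibility and separation hypotheses \cite{BHR,HR,LPZ}. For general $\mu$ and $E$, to our knowledge, no substitute formula was known. Nor was it known whether the dimensions are almost surely constant, even in the plane.

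Our formulas use arbitrary subsets of $\Sigma$ where the earlier ones use cylinders. The map $A_x\colon\ba\mapsto\pi^\ba x$ is linear, so we regard it as a $d\times md$ matrix. For a non-empty bounded set $F$ of $d\times q$ matrices, define its {\it widths} by
$$
\alpha_k(F)=\min_{\dim V=k-1}\ \sup_{A,A'\in F}\|P_{V^\perp}(A-A')\|,\qquad k=1,\dots,d.
$$
Here $V$ ranges over linear subspaces of $\R^d$, and $P_{V^\perp}$ is the orthogonal projection onto $V^\perp$. Widths increase with $F$ and do not change under closure. The widths of $\{A,A'\}$ are the singular values of $A-A'$. The widths of $F\subset\Sigma$ are defined to be those of $\{A_x:x\in F\}$.

For $0<s\le d$ with $k=\lceil s\rceil$, for $r>0$ and for $1\le p\le d$, put
$$
\phi^s(F)=\alpha_1(F)\cdots\alpha_{k-1}(F)\,\alpha_k(F)^{s-k+1},\qquad
\psi^{(p)}_r(F)=\prod_{j=1}^p\max\Big\{1,\frac{\alpha_j(F)}r\Big\}.
$$
Taking countable and finite covers of $E$ respectively, define
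$$
\W^s(E)=\inf\sum_j\phi^s(F_j),\qquad \Psi_r^{(p)}(E)=\inf\sum_j\psi^{(p)}_r(F_j).
$$
We omit the superscript $(p)$ when $p=d$. Let $\dim_\W E$ be the infimum of those $s\in(0,d]$ for which $\W^s(E)=0$, or $d$ if there are none. Let $\underline{\dim}_\Psi E$ and $\overline{\dim}_\Psi E$ be the lower and upper limits of $\log\Psi_r(E)/\log(1/r)$ as $r\to0$.

To treat measures, put $r_n=2^{-n}$. Let $\ell(n)$ be the least $\ell$ with $\alpha_+^\ell\le r_n$, and let $\F_n$ be the finite family of non-empty unions of cylinders of length $\ell(n)$. Given $\mu\in\mathcal P(\Sigma)$, let $\Theta_n=\Theta_n(\mu,\cdot)$ be a function which
\begin{equation}\label{e-Theta}
\text{maximises }\int\log g\,d\mu\ \text{ over }\ g\in\operatorname{conv}\Big\{\frac{\mathbf 1_F}{\psi_{r_n}(F)}:F\in\F_n\Big\}.
\end{equation}
This convex set is compact and contains a positive constant. So $\Theta_n$ exists and is positive $\mu$-a.e., and by strict concavity it is unique up to $\mu$-null sets. Set
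$$
S^*(\mu,x)=\liminf_{n\to\infty}\frac{\log\Theta_n(x)}{\log r_n},\qquad
D^*(\mu,x)=\limsup_{n\to\infty}\frac{\log\Theta_n(x)}{\log r_n},
$$
and $D^*(E)=\sup\{\esssup_x D^*(\mu,x):\mu\in\mathcal P(\Sigma),\ \operatorname{spt}\mu\subset E\}$. None of these quantities involves $\ba$.

We say that {\it condition} (H) holds if at least one of the following is true:
\begin{itemize}
\item[(a)] $d\le2$;
\item[(b)] $T_1,\dots,T_m$ are simultaneously diagonalisable over $\C$;
\item[(c)] $\|T_i\|+\|T_j\|<1$ for all $i\ne j$.
\end{itemize}
Our first result concerns measures.

\begin{thm}\label{thm-measure}
Let $\mu\in\mathcal P(\Sigma)$.
\begin{itemize}
\item[(i)] For every $\ba$ and $\mu$-a.e.~$x$,
$$\lloc(\pi^\ba_*\mu,\pi^\ba x)\le S^*(\mu,x),\qquad \uloc(\pi^\ba_*\mu,\pi^\ba x)\le D^*(\mu,x).$$
\item[(ii)] For almost every $\ba$ and $\mu$-a.e.~$x$,
$$\lloc(\pi^\ba_*\mu,\pi^\ba x)\ge\min\{2,S^*(\mu,x)\}.$$
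\item[(iii)] Assume {\rm (H)}. Then for almost every $\ba$ and $\mu$-a.e.~$x$,
$$\lim_{n\to\infty}\frac1n\log\frac{\pi^\ba_*\mu(B(\pi^\ba x,r_n))}{\Theta_n(x)}=0,$$
and so both inequalities in {\rm (i)} are equalities.
\end{itemize}
\end{thm}

Thus under (H) the lower and upper Hausdorff and packing dimensions of $\pi^\ba_*\mu$ are almost surely constant. Moreover, $\pi^\ba_*\mu$ is exact dimensional for almost every $\ba$ precisely when $\frac1n\log\Theta_n$ converges $\mu$-a.e.\ to a constant. The corresponding result for sets reads as follows.

\begin{thm}\label{thm-set}
Let $E\subset\Sigma$ be a non-empty analytic set.
\begin{itemize}
\item[(i)] For every $\ba$,
\begin{align*}
\dH\pi^\ba(E)&\le\dim_\W E,&\dP\pi^\ba(E)&\le D^*(E),\\
\underline{\dim}_{\rm B}\pi^\ba(E)&\le\underline{\dim}_\Psi E,&\overline{\dim}_{\rm B}\pi^\ba(E)&\le\overline{\dim}_\Psi E.
\end{align*}
\item[(ii)] For almost every $\ba$, $\dH\pi^\ba(E)\ge\min\{2,\dim_\W E\}$.
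\item[(iii)] Assume {\rm (H)}. Then for almost every $\ba$ all four inequalities in {\rm (i)} are equalities.
\end{itemize}
\end{thm}

The main new statements are part (ii) of each theorem and case (a) of part (iii). They ask nothing of the matrices beyond contraction. For instance, each dimension of a planar attractor $\pi^\ba(\Sigma)$ equals its maximum over all translations for almost every $\ba$. Case (b) is more elementary. Case (c) is the setting of \cite{FLM}, and there our quantities necessarily agree with the almost sure values found in that paper.

It is natural to ask whether the formulas hold in full for every $d$. They do not, and the constant $2$ is optimal.

\begin{thm}\label{thm-sharp}
For every $d\ge3$ there is a tuple of contracting linear similarities of $\R^d$ with the following property. For each $s\in(2,3]$ there are a compact set $E\subset\Sigma$ and a measure $\mu\in\mathcal P(\Sigma)$ supported on $E$ such that $\dim_\W E=s$ and $S^*(\mu,x)\ge s$ for $\mu$-a.e.~$x$, whereas $\dH\pi^\ba(E)\le2$ for every $\ba$.
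\end{thm}

One may still ask for the qualitative conclusion. Say that $(T_1,\dots,T_m)$ has the {\it maximality property} if, for every $\bb\in\R^{md}$, every $\mu\in\mathcal P(\Sigma)$ and every analytic $E\subset\Sigma$, the following hold for almost every $\ba$:
\begin{itemize}
\item for $\mu$-a.e.~$x$, each local dimension of $\pi^\ba_*\mu$ at $\pi^\ba x$ is at least the corresponding one of $\pi^\bb_*\mu$ at $\pi^\bb x$;
\item each of the four dimensions of $\pi^\ba(E)$ is at least the corresponding one of $\pi^\bb(E)$.
\end{itemize}
This property holds under (H). It implies almost sure constancy: for sets take a maximising sequence of vectors $\bb$, and for measures apply Fubini's theorem to the pairs $(\ba,\bb)$.

We compare it with the following statement, a standard consequence of the Kakeya maximal conjecture in $\R^{d+1}$. A {\it $\delta$-tube} is the $\delta$-neighbourhood of a unit segment, and $|\cdot|$ denotes volume.

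\smallskip
\noindent$({\rm K}_d)$ {\it For each $\epsilon>0$ there is $\eta>0$ such that, for all small $\delta$, if $T$ ranges over $\delta$-tubes in $\R^{d+1}$ with $\delta$-separated directions, and $Y(T)\subset T$ are measurable with $|Y(T)|\ge\delta^\eta|T|$, then $|\bigcup Y(T)|\ge\delta^\epsilon\sum|T|$.}

\begin{thm}\label{thm-kakeya}
Let $d\ge2$.
\begin{itemize}
\item[(i)] If $({\rm K}_d)$ holds, then every tuple of contracting invertible $d\times d$ matrices has the maximality property.
\item[(ii)] Suppose that the tuple in Example \ref{ex} has the maximality property, even if only for the Hausdorff dimension of compact sets. Then every subset of $\R^{d+1}$ containing a unit segment in every direction has Hausdorff dimension $d+1$.
\end{itemize}
\end{thm}

We do not prove the maximality property unconditionally for $d\ge3$. By part (ii), doing so for all $d$ would prove the Kakeya conjecture. Part (ii) also shows that the planar case of Theorem \ref{thm-set} contains the three-dimensional Kakeya theorem of Wang and Zahl \cite{WZ}, so some input of that strength is unavoidable.

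The main step is Theorem \ref{thm-cover}, a covering theorem for families of linear maps $\R^q\to\R^d$. We restrict the maps to a random line and compose them with a random map onto $\R^2$. We then apply the estimate of \cite{WZ} (see also \cite{GWZ}), and lift the resulting planks back by a second moment argument. For $d=2$ the graphs of the maps are planes of codimension two. In that case Theorem \ref{thm-cover} is a Kakeya estimate under convex Wolff axioms, of the kind recently obtained by Lai, Pang, Sethi and Wang \cite{LPSW}, and we claim no novelty for it. Our proof does not use their work and applies in every codimension.

Several other ideas are borrowed. The choice of scales in that proof is a variant of Wolff's two-ends reduction \cite{Wol}. The variational problem \eqref{e-Theta} defines the entropy of a convex corner \cite{CKLMS}. Theorem \ref{thm-sharp} uses the classical singular space of skew-symmetric $3\times3$ matrices \cite{Lov}. Theorem \ref{thm-kakeya} is related to the equivalences of Keleti and M\'ath\'e \cite{KM}.

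Section \ref{S2} contains the covering theorem, and Section \ref{S3} gives the covering estimates for coding maps. Theorems \ref{thm-measure} and \ref{thm-set} are proved in Sections \ref{S4} and \ref{S5}, and Theorems \ref{thm-sharp} and \ref{thm-kakeya} in Section \ref{S6}. Section \ref{S7} lists what remains open.

\section{A covering theorem for linear maps}\label{S2}

We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of the scale. Let $N_r(Z)$ be the least number of closed balls of radius $r$ that cover $Z$, and let $\|\nu\|$ be the total mass of a measure $\nu$. In this section $\X$ is a bounded set of $d\times q$ matrices, $B$ is the closed unit ball of $\R^q$, and $\Leb$ is Lebesgue measure on $\R^q$.

\begin{de}\label{de-cover}
Let $0<r<1$ and $M\ge1$. An {\it $(r,M)$-target} is a Borel set $S\subset B\times\R^d$ whose sections satisfy $N_r(S_a)\le M$ for all $a\in B$. Put
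$$\Lambda(S,\lambda)=\big\{A\in\X:\ \Leb\{a\in B:Aa\in S_a\}\ge\lambda\big\}.$$
A family $\Phi=(\Phi_r)$ of finite non-negative monotone set functions on $\X$ has the {\it covering property} if for each $\epsilon>0$ there is $\eta>0$ such that
$$\Phi_r(\Lambda(S,r^\eta))\le r^{-\epsilon}M$$
for all sufficiently small $r$, all $M\ge1$ and all $(r,M)$-targets $S$.
\end{de}

This section is devoted to the following result.

\begin{thm}\label{thm-cover}
If $d\ge2$, then $\Psi^{(2)}$ has the covering property on $\X$.
\end{thm}

\subsection{Auxiliary results}

Call a finitely supported measure $\nu$ on $\X$ {\it $(r,p)$-spread} if $\nu(F)\le\psi^{(p)}_r(F)$ for all non-empty $F$. Part (i) of the next lemma is the usual greedy covering bound \cite{Chv}.

\begin{lem}\label{lem-greedy}
\begin{itemize}
\item[(i)] Let $c$ be a positive function on the non-empty subsets of a finite set $Z$. Suppose that every non-empty $Z'\subset Z$ has a non-empty subset $F$ with $c(F)\le L\,\#F/\#Z'$. Then $Z$ has a partition $\{F_j\}$ with $\sum c(F_j)\le L(1+\log\#Z)$.
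\item[(ii)] Let $\Lambda\subset\X$ and $r<1/2$. If $\|\nu\|\le L$ for every $(r,p)$-spread measure $\nu$ supported in $\Lambda$, then $\Psi_r^{(p)}(\Lambda)\lesssim L\log(1/r)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Remove such sets $F$ one after another. A step that reduces the cardinality from $k$ to $k'$ costs at most $L(k-k')/k\le L\sum_{k'<i\le k}1/i$.

(ii) Let $Z$ be a maximal $r$-separated subset of $\Lambda$, so that $\log\#Z\lesssim\log(1/r)$. For $Z'\subset Z$ put $\Delta=\max_{F\subset Z'}\#F/\psi_r^{(p)}(F)$. Counting measure on $Z'$, divided by $\Delta$, is $(r,p)$-spread. Hence $\#Z'\le L\Delta$, and (i) applies with $c=\psi_r^{(p)}$. The $r$-neighbourhoods of the resulting sets cover $\Lambda$, and taking them increases each width by at most $2r$.
\end{proof}

Two tubes are {\it essentially distinct} if their intersection has at most half the volume of either. We use the theorem of Wang and Zahl in the following form.

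\begin{thm}[{\cite[Corollary 1.10]{WZ}}]\label{thm-WZ}
For each $\epsilon>0$ there is $K$ such that the following holds for all small $\delta$. Let $\mathbb T$ be a set of essentially distinct $\delta$-tubes in the unit ball of $\R^3$, and let $Y(T)\subset T$ be measurable with $\sum|Y(T)|\ge\lambda\sum|T|$. Then
$$\Big|\bigcup_{T\in\mathbb T}Y(T)\Big|\ge\frac{\delta^\epsilon\lambda^K}{\Delta}\sum_{T\in\mathbb T}|T|,\qquad\text{where }\ \Delta=\sup_{W\text{ convex}}\ \frac1{|W|}\sum_{T\in\mathbb T,\,T\subset W}|T|.$$
\end{thm}

A {\it plank of type $(\alpha,\beta)$} is a translate of $U\times U\subset\R^2\times\R^2$, where $U$ is a rectangle centred at $0$ with sides $\alpha\le\beta$.

\begin{lem}\label{lem-plank}
For each $\epsilon>0$ there is $\eta>0$ such that the following holds for all small $\delta$. Let $S\subset[0,1]\times\R^2$ be Borel with $N_\delta(S_t)\le M$ for all $t$. Let $L$ be a set of pairs $(u,v)\in\R^2\times\R^2$ with $|u|,|v|\le2$, for each of which $\{t:u+tv\in S_t\}$ has length at least $\delta^\eta$. Then $L$ is covered by finitely many planks of types $(\alpha_j,\beta_j)$, with
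$$\delta\le\alpha_j\le\beta_j\lesssim1,\qquad\sum_j\alpha_j\beta_j\le\delta^{2-\epsilon}M.$$
\end{lem}

\begin{proof}
Let $Z$ be a maximal $C_0\delta$-separated subset of $L$, where $C_0$ is a large constant. Apply the contraction $(t,z)\mapsto((t-\frac12)/4,z/100)$ to the segments $\{(t,u+tv):0\le t\le1\}$, $(u,v)\in Z$. Extend the images to unit length about their midpoints and thicken them by $\delta$. This gives essentially distinct $\delta$-tubes in the unit ball. Let $Y(T)$ be the image of
$$\{(t,z):u+tv\in S_t,\ |z-u-tv|\le\delta\}.$$
Then $|Y(T)|\gtrsim\delta^\eta|T|$ and $|\bigcup Y(T)|\lesssim M\delta^2$.

Take $K$ from Theorem \ref{thm-WZ} for the exponent $\epsilon/4$, and put $\eta=\epsilon/(4K)$. For every non-empty $Z'\subset Z$, the theorem gives a convex set $W$ containing the tubes of a non-empty set $F\subset Z'$, with
$$|W|\lesssim\delta^{2-\epsilon/2}M\,\#F/\#Z'.$$
For $i=0,1$ let $K_i=\operatorname{conv}\{u+iv:(u,v)\in F\}+B(0,\delta)$. The preimage of $W$ is convex and contains $\{i\}\times K_i$. So its sections at heights in $[\frac13,\frac23]$ contain translates of $\frac13(K_0+K_1)$. Hence $K_0+K_1$ has area $\lesssim|W|$, and it lies in a circumscribed rectangle $R$ of area $\lesssim|W|$. For $(u,v),(u',v')\in F$, both $u-u'$ and $v-v'$ lie in $2(R-R)$. Thus the $C_0\delta$-neighbourhood of $F$ lies in a plank with $\delta\le\alpha\le\beta\lesssim1$ and $\alpha\beta\lesssim|W|$. Now apply Lemma \ref{lem-greedy}(i), noting that $\#Z\lesssim\delta^{-4}$.
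\end{proof}

Assume $d\ge2$. Let $b$ be uniformly distributed in $B$. Independently, let $G$ be uniformly distributed in the Hilbert--Schmidt unit ball of $2\times d$ matrices.

\begin{lem}\label{lem-prob}
Let $s>0$, let $z\in\R^d$, and let $D$ be a $d\times q$ matrix with $\|D\|\le2$. Then
\begin{itemize}
\item[(i)] $\PP\{|Gz|\le s\}\lesssim(s/|z|)^2$;
\item[(ii)] $\PP\{|GDb|\le s\}\lesssim s/\|D\|$;
\item[(iii)] $\PP\{|\det(Gz,GDb)|\le s\}\lesssim s\log(2+1/s)/\|P_{z^\perp}D\|$ if $|z|=1$.
\end{itemize}
\end{lem}

\begin{proof}
For orthonormal $z,z'$, the pair $(Gz,Gz')$ has a fixed, bounded, compactly supported density on $\R^4$. This gives (i). Since $|y|^{-1}$ is locally integrable on $\R^2$, it also gives $\PP\{|\det(Gz,Gz')|\le s\}\lesssim s$.

For any matrix $D'$ there is a unit vector $\xi$ with $|D'b|\ge\|D'\||\langle\xi,b\rangle|$ for all $b$, and $\langle\xi,b\rangle$ has bounded density. For (ii), integrate $\min\{1,(s/|Db|)^2\}$ over $b$. For (iii), write $\det(Gz,GDb)=|P_{z^\perp}Db|\det(Gz,Gz')$ with a unit vector $z'\perp z$ depending on $b$, and integrate $\min\{1,s/|P_{z^\perp}Db|\}$ over $b$.
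\end{proof}

\subsection{Proof of Theorem \ref{thm-cover}}

By scaling, assume that $\|A\|\le1$ on $\X$. Suppose the theorem is false. By Lemma \ref{lem-greedy}(ii) there are $\epsilon\in(0,1)$ and a sequence of examples with $r\to0$ and $\eta\to0$, each consisting of an $(r,M)$-target $S$ and an $(r,2)$-spread measure $\nu$ supported in $\Lambda(S,r^\eta)$, with $\|\nu\|>r^{-\epsilon}M$.

We write $X\lessapprox Y$ if $X\le r^{-o(1)}Y$ along this sequence, uniformly in all other variables. We write $X\approx Y$ if this holds in both directions. Since $\nu$ is spread, for every matrix $A$ and every unit vector $w\in\R^d$,
\begin{equation}\label{e-KT0}
\nu\{A':\|A'-A\|\le\beta,\ \|P_{w^\perp}(A'-A)\|\le\alpha\}\lesssim\alpha\beta/r^2\qquad(r\le\alpha\le\beta).
\end{equation}

\smallskip
{\bf Step 1. Choice of scales.} Put $\tau=\epsilon/4$ and
$$g(a,A;\sigma,\rho)=\nu\{A':|(A'-A)a|\le\sigma,\ \|A'-A\|\le\rho\}.$$
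For fixed $a$, cover $S_a$ by at most $M$ balls of radius $r$. This shows that the matrices $A$ with $Aa\in S_a$ and $g(a,A;2r,2)<r^{-\epsilon/2}$ have mass at most $Mr^{-\epsilon/2}\le r^{\epsilon/2}\|\nu\|$. On the other hand, the pairs $(a,A)$ with $Aa\in S_a$ have $(\Leb\times\nu)$-measure at least $r^\eta\|\nu\|$. So the pairs with $g(a,A;2r,2)\ge r^{-\epsilon/2}$ have measure $\gtrapprox\|\nu\|$.

For each such pair choose $\sigma\le\rho$ in $\{2^jr:j\ge1\}\cap(0,4]$ to maximise $\sigma^{\tau-2}\rho^{-\tau}g(a,A;\sigma,\rho)$. Comparison with the smallest $\sigma$ and the largest $\rho$, together with \eqref{e-KT0}, gives
$$r^{-\epsilon/4}\le r^{-\epsilon/2}(r\rho/\sigma)^\tau\lesssim(r/\sigma)^2g(a,A;\sigma,\rho)\lesssim(\rho/\sigma)^2.$$
By pigeonholing, there is a Borel set $Y$ of pairs, of measure $\gtrapprox\|\nu\|$, on which $\sigma$ and $\rho$ are constant and $(r/\sigma)^2g(a,A;\sigma,\rho)\in[\mm,2\mm)$ for a single number $\mm$. Thus
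\begin{equation}\label{e-large}
\mm\gtrsim r^{-\epsilon/4}.
\end{equation}
Moreover $\delta:=\sigma/(2\rho)$ satisfies $r\lesssim\delta\lesssim r^{\epsilon/8}$, so $r^{o(1)}$ and $\delta^{o(1)}$ have the same meaning. By maximality, for $(a,A)\in Y$ and all $\sigma',\rho'\ge\sigma$,
$$g(a,A;\sigma',\rho')\lesssim(\sigma'/\sigma)^{2-\tau}(\rho'/\rho)^\tau g(a,A;\sigma,\rho).$$
(Round $\sigma'$ and $\rho'$ up to admissible values. The left side is unaffected by lowering $\rho'>2$ to $2$, or $\sigma'>\rho'$ to $\rho'$.)

Cover $\X$ by balls $B(A_0,\rho)$ whose doubles have bounded overlap. For one of them, the part of $Y$ with $A\in B(A_0,\rho)$ has measure $\gtrapprox\nu(B(A_0,2\rho))>0$. Replace $Y$ by this part and $\nu$ by $(r/\sigma)^2\nu|_{B(A_0,2\rho)}$. Then transport both by $A\mapsto(A-A_0)/(2\rho)$.

The new $\nu$ is supported in the unit ball, $(\Leb\times\nu)(Y)\gtrapprox\|\nu\|$, and \eqref{e-KT0} holds with $\delta$ in place of $r$. From now on $\sigma$ and $\rho$ are free variables again. For $(a,A)\in Y$ we have
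\begin{align}
\nu\{A':|(A'-A)a|\le\delta\}&\ge\mm,\label{e-lower}\\
\nu\{A':|(A'-A)a|\le\sigma,\ \|A'-A\|\le\rho\}&\lesssim\mm\,(\sigma/\delta)^{2-\tau}\rho^\tau\qquad(\sigma,\rho\ge\delta).\label{e-upper}
\end{align}
Put $k_a(D)=\min\{1,\delta/|Da|\}^2$. Summing \eqref{e-upper} over dyadic $\sigma$ gives, for $(a,A)\in Y$ and $\delta\le\rho\le1$,
\begin{equation}\label{e-kernel}
\begin{split}
\int k_a(A'-A)\,d\nu(A')&\lesssim\mm,\\
\int_{\{\|A'-A\|\le\rho\ \text{ or }\ |(A'-A)a|\ge\delta/\rho\}}k_a(A'-A)\,d\nu(A')&\lesssim\mm\rho^\tau.
\end{split}
\end{equation}
Finally, \eqref{e-lower} and a packing argument give
\begin{equation}\label{e-M1}
N_{2\delta}(\{Aa:(a,A)\in Y\})\le M_1:=\|\nu\|/\mm\qquad(a\in B).
\end{equation}
We shall prove that $\mm\lessapprox1$, which contradicts \eqref{e-large}.

\smallskip
{\bf Step 2. Clusters and cells.} Let $\omega=(a,b,t,G)$ have independent entries, with $a$ uniform in $B$, $t$ uniform in $[0,1]$, and $b,G$ as in Lemma \ref{lem-prob}. Put $c=a-tb\in2B$. Call $A\in\operatorname{spt}\nu$ {\it popular} for $(c,b)$ if $\{t'\in[0,1]:(c+t'b,A)\in Y\}$ has length at least $\lambda$.

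The map $(a,b,t)\mapsto(c,b,t)$ preserves Lebesgue measure. So the pairs $(\omega,A)$ with $(a,A)\in Y$ and $A$ not popular have $(\PP\times\nu)$-measure at most $2^q\lambda\|\nu\|$. Choose $\lambda\approx1$ so that this is at most half the measure of $\{(\omega,A):(a,A)\in Y\}$, and discard these pairs.

Fix $(c,b,G)$. By \eqref{e-M1}, Lemma \ref{lem-plank} applies at scale $2\delta$ to the sections
$$\{GA(c+t'b):(c+t'b,A)\in Y\},\qquad t'\in[0,1].$$
Since $\lambda\approx1$, we may let the exponent in that lemma tend to zero slowly. Hence the pairs $(GAc,GAb)$ with $A$ popular are covered by planks with $\sum\alpha_j\beta_j\lessapprox M_1\delta^2$. Assign each popular $A$ to one plank containing its pair. After a bounded enlargement, the planks have dyadic types and are taken from a fixed countable list. As $\nu$ has finite support, all choices can then be made Borel in $(c,b,G)$.

By pigeonholing, we keep only those $(\omega,A)$ for which the plank of $A$ has one fixed type $(\alpha,\beta)$, where $\delta\le\alpha\le\beta\lesssim1$. By Lemma \ref{lem-prob}(i), \eqref{e-kernel} and Markov's inequality, for a suitable $\Gamma\approx1$ we may also discard the pairs with
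$$\nu\{A':|G(A'-A)a|\le2\delta\}>\Gamma\mm.$$
The remaining set $H$ has measure $\gtrapprox\|\nu\|=M_1\mm$.

For each $\omega$, divide the section $H_\omega$ into {\it clusters} according to the assigned plank. Divide each cluster into {\it cells} according to the square of the $\delta$-grid that contains $GAa$. There are $\lessapprox M_1\delta^2/(\alpha\beta)$ clusters. Since $GAa=GAc+tGAb$, each cluster has $\lesssim\alpha\beta/\delta^2$ cells. Each cell has mass at most $\Gamma\mm$.

For a suitably small $\gamma\approx1$, the cells of mass less than $\gamma\mm$ and the clusters of mass less than $\gamma\mm\alpha\beta/\delta^2$ therefore carry at most half the measure of $H$. By Fubini's theorem we can fix $a$, $t$ and $A$, with $(a,A)\in Y$, and a set $\Omega$ of pairs $(b,G)$ with $\PP(\Omega)\gtrapprox1$, on which $A\in H_\omega$ lies in no such light cell or cluster.

Translate so that $A=0$. For $(b,G)\in\Omega$, let $F'\subset F$ be the cell and the cluster containing $0$, and let $U$ be the rectangle of the corresponding plank. All three depend on $(b,G)$. We have
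\begin{gather}
\nu(F')\gtrapprox\mm,\qquad |GDa|\le2\delta\quad(D\in F'),\label{e-cell}\\
\nu(F)\gtrapprox\mm\alpha\beta/\delta^2,\qquad GDa,\ GDb\in4U\quad(D\in F),\label{e-cluster}\\
\nu\{D\in F:|Da|\le s\}\lessapprox\mm\alpha s/\delta^2\qquad(s\ge\delta).\label{e-short}
\end{gather}
The last bound holds because any translate of $4U\cap B(0,s)$ meets $\lesssim\alpha s/\delta^2$ grid squares.

\smallskip
{\bf Step 3. A direction independent of $(b,G)$.} By \eqref{e-cell},
$$\int\PP\{(b,G)\in\Omega:D\in F'\}\,d\nu(D)\gtrapprox\mm.$$
By Lemma \ref{lem-prob}(i) the integrand is $\lesssim k_a(D)$. Hence, by \eqref{e-kernel}, for a suitably small $\rho\approx1$ at least half of the integral comes from the set $\{D:\|D\|>\rho,\ |Da|<\delta/\rho\}$. This set has mass $\lessapprox\mm$ by \eqref{e-upper}.

So there are a matrix $D_0$ with $\|D_0\|\gtrapprox1$ and a set $\Omega'\subset\Omega$ with $\PP(\Omega')\gtrapprox1$, such that $D_0\in F$ for all $(b,G)\in\Omega'$. On $\Omega'$ we have $|GD_0b|\lesssim\beta$ by \eqref{e-cluster}. Lemma \ref{lem-prob}(ii) then forces $\beta\gtrapprox1$. Choose a unit vector $\xi$ with $|D_0\xi|=\|D_0\|$, and put $w=D_0\xi/\|D_0\|$.

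\smallskip
{\bf Step 4. The mass of a cluster.} Since $\beta\gtrapprox1$, \eqref{e-cluster} and \eqref{e-short} give a number $s\approx1$ such that $\nu\{D\in F:|Da|>s\}\gtrapprox\mm\alpha/\delta^2$ on $\Omega'$. Therefore
\begin{equation}\label{e-final}
\frac{\mm\alpha}{\delta^2}\lessapprox\int_{|Da|>s}\PP\{(b,G)\in\Omega':D\in F\}\,d\nu(D).
\end{equation}
Fix $D$ with $|Da|>s$, and put $z=Da/|Da|$. If $(b,G)\in\Omega'$ and $D\in F$, then $GDa$, $GDb$ and $GD_0b$ all lie in $4U$. Hence
$$|\det(Gz,GDb)|+|\det(Gz,GD_0b)|\lesssim\alpha\beta/s\lessapprox\alpha.$$
By Lemma \ref{lem-prob}(iii), applied to $D$ and to $D_0$, the integrand in \eqref{e-final} is $\lessapprox\alpha/\sigma$, where $\sigma=\|P_{z^\perp}D\|+\|P_{z^\perp}D_0\|$. Now $|P_{w^\perp}z|=|P_{z^\perp}w|\le\sigma/\|D_0\|$, so
$$\|P_{w^\perp}D\|\le\|P_{z^\perp}D\|+\|D\|\,|P_{w^\perp}z|\lessapprox\sigma.$$
Thus the integrand is $\lessapprox\min\{1,\alpha/\|P_{w^\perp}D\|\}$.

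By \eqref{e-KT0} at scale $\delta$, we have $\nu\{D:\|P_{w^\perp}D\|\le u\}\lesssim u/\delta^2$ for $\delta\le u\le2$. Summing over dyadic $u\ge\alpha$ shows that the right side of \eqref{e-final} is $\lessapprox\alpha/\delta^2$. So $\mm\lessapprox1$, which is the required contradiction.\qed

\section{Covering estimates for coding maps}\label{S3}

From now on $q=md$, and we use Definition \ref{de-cover} on $\Sigma$ by identifying $x$ with $A_x$. Note that $\|A_x-A_y\|\lesssim\alpha_+^{|x\wedge y|}$. Consequently, if $\widehat F\in\F_n$ is the union of the cylinders of length $\ell(n)$ that meet $F$, then
\begin{equation}\label{e-hat}
\psi_{r_n}^{(p)}(\widehat F)\lesssim\psi^{(p)}_{r_n}(F).
\end{equation}
All our upper bounds on dimension come from the next lemma, in which $\mathcal H^s_\infty$ denotes Hausdorff content.

\begin{lem}\label{lem-upper}
For each $\ba$ there is $C$ such that $N_r(\pi^\ba F)\le C\psi_r(F)$ and $\mathcal H^s_\infty(\pi^\ba F)\le C\phi^s(F)$ for all non-empty $F\subset\Sigma$, all $r>0$ and all $0<s\le d$.
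\end{lem}

\begin{proof}
Let $W$ be the closed convex hull of $\{(A_x-A_y)\bb:x,y\in F,\ \bb\in B\}$. By John's theorem there is a centred, possibly degenerate, ellipsoid $\mathcal E$ with $\mathcal E\subset W\subset\sqrt d\,\mathcal E$. The first inclusion shows that the $k$-th semi-axis of $\mathcal E$ is at most $\alpha_k(F)$. So $\pi^\ba F$ lies in a box with sides $2\sqrt d\,|\ba|\alpha_k(F)$, $1\le k\le d$, which gives the first bound.

For the second, let $k=\lceil s\rceil$ and $r=\alpha_k(F)$. If $r>0$, then $r^s\psi_r(F)=\phi^s(F)$. If $r=0$, then $\pi^\ba F$ lies in a plane of dimension $k-1<s$.
\end{proof}

\begin{pro}\label{pro-H}
If {\rm (H)} holds, then $\Psi$ has the covering property on $\Sigma$.
\end{pro}

\begin{proof}
For $d=2$ this is Theorem \ref{thm-cover}, and $d=1$ falls under (b). So assume (b) or (c). We claim that, for each $x$ and each $r<1/2$, $\Sigma$ is a union of $O(\log^d(1/r))$ sets $F$ such that
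\begin{equation}\label{e-shell}
\psi_r(F)\lesssim\psi_r(\{x,y\})\qquad\text{for all }y\in F.
\end{equation}

In case (b), make a linear change of coordinates, which alters widths by bounded factors. Then $\R^d=\bigoplus V_j$, where each $V_j$ is $\R$ or $\C$ and every $T_i$ acts on $V_j$ by a scalar. The map $A_x-A_y$ is a direct sum of real or complex linear functionals $V_j^m\to V_j$. Its singular values are their norms $s_j(y)$, repeated $\dim_\R V_j$ times. Group the points $y$ according to the dyadic sizes of the numbers $\max\{r,s_j(y)\}$. These groups satisfy \eqref{e-shell}.

In case (c), let $\ell$ be least with $\alpha_+^\ell\le r$. Use the cylinder $[x|\ell]$, for which $\psi_r\lesssim1$, and the sets $F_j=\{y:|x\wedge y|=j\}$ for $j<\ell$. Clearly $\alpha_k(F_j)$ is at most a constant times the $k$-th singular value of $T_{x|j}$. So it suffices to bound the least singular value of $A_{x'}-A_{y'}$ from below when $x'_1=i\ne i'=y_1'$.

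Given a unit vector $w$, take $a_i=(1-\|T_i\|)w$ and $a_{i'}=-(1-\|T_{i'}\|)w$, and let the other translations be $0$. The attractor then lies in the unit ball, so
$$\langle\pi^\ba x'-\pi^\ba y',w\rangle\ge2(1-\|T_i\|-\|T_{i'}\|)>0.$$
This is the required bound, and the claim follows.

Now let $S$ be an $(r,M)$-target, and let $\nu$ be an $(r,d)$-spread measure supported in $\Lambda(S,r^\eta)$. The singular value decomposition gives
$$\Leb\{\ba\in B:|\pi^\ba x-\pi^\ba y|\le2r\}\lesssim\psi_r(\{x,y\})^{-1}.$$
By \eqref{e-shell}, the integral of the right side with respect to $d\nu(y)$ is $\lesssim\log^d(1/r)$. Two applications of the Cauchy--Schwarz inequality give
\begin{align*}
r^{2\eta}\|\nu\|^2&\lesssim\int_B\nu\{x:\pi^\ba x\in S_\ba\}^2\,d\ba\\
&\le M\int_B(\nu\times\nu)\{(x,y):|\pi^\ba x-\pi^\ba y|\le2r\}\,d\ba\lesssim M\|\nu\|\log^d(1/r).
\end{align*}
Take $\eta=\epsilon/3$ and apply Lemma \ref{lem-greedy}(ii).
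\end{proof}

\section{Local dimensions of projected measures}\label{S4}

In this section we prove Theorem \ref{thm-measure}. Fix $\mu\in\mathcal P(\Sigma)$ and write $\mu^\ba(x,r)=\pi^\ba_*\mu(B(\pi^\ba x,r))$. Local dimensions can be computed along the sequence $(r_n)$.

\begin{proof}[Proof of Theorem \ref{thm-measure}(i)]
Suppose that $\pi^\ba F$ is covered by $N$ Borel sets of diameter at most $r$. Then $\int_F\mu^\ba(x,r)^{-1}d\mu(x)\le N$, because each of these sets contributes at most $1$. Thus for every Borel set $F$,
\begin{equation}\label{e-inverse}
\int_F\frac{d\mu(x)}{\mu^\ba(x,r)}\lesssim N_r(\pi^\ba F).
\end{equation}
Since $\Theta_n$ is a convex combination of the functions $\mathbf 1_F/\psi_{r_n}(F)$, Lemma \ref{lem-upper} gives $\int\Theta_n(x)\mu^\ba(x,r_n)^{-1}d\mu(x)\lesssim1$. By Markov's inequality and the Borel--Cantelli lemma, for $\mu$-a.e.~$x$,
\begin{equation}\label{e-masslower}
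\mu^\ba(x,r_n)\ge n^{-2}\Theta_n(x)\qquad\text{for all large }n.
\end{equation}
Both inequalities follow.
\end{proof}

The reverse estimates use the optimality of $\Theta_n$ and a general consequence of the covering property.

\begin{lem}\label{lem-opt}
For every Borel set $F\subset\Sigma$ we have $\int_F\Theta_n^{-1}d\mu\lesssim\Psi_{r_n}(F)$.
\end{lem}

\begin{proof}
Let $F\in\F_n$. The function $t\mapsto\int\log\big((1-t)\Theta_n+t\mathbf 1_F/\psi_{r_n}(F)\big)d\mu$ on $[0,1]$ is largest at $t=0$. Its derivative there is therefore non-positive, which says that $\int_F\Theta_n^{-1}d\mu\le\psi_{r_n}(F)$. For general $F$, sum over a cover and use \eqref{e-hat}.
\end{proof}

\begin{pro}\label{pro-transfer}
Suppose that $\Phi$ has the covering property on $\Sigma$. Let $h_n\ge0$ be Borel functions with $\int_Fh_n\,d\mu\lesssim\Phi_{r_n}(F)$ for all Borel sets $F$. Then for almost every $\ba$, for $\mu$-a.e.~$x$ and for every $\epsilon>0$,
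$$h_n(x)\,\mu^\ba(x,r_n)\le r_n^{-\epsilon}\qquad\text{for all large }n.$$
\end{pro}

\begin{proof}
Since $\mu^{t\ba}(x,r)\le\mu^\ba(x,r)$ for $t\ge1$, it suffices to treat $\ba\in B$ and one fixed $\epsilon$. Let $\eta$ correspond to $\epsilon/2$ in Definition \ref{de-cover}, and write $r=r_n$ with $n$ large.

A target whose sections are all one fixed large ball shows that $\Phi_r(\Sigma)\le r^{-d-1}$. Hence $\mu\{h_n>r^{-d-2}\}\lesssim r$. Where $h_n<1$ the desired inequality is trivial. It remains to consider the $O(n)$ sets $\Sigma_j=\{2^j\le h_n<2^{j+1}\}$ with $1\le2^j\le r^{-d-2}$. Put
$$S^j=\{(\ba,z)\in B\times\R^d:\ \pi^\ba_*\mu(B(z,r))\ge r^{-\epsilon}2^{-j-1}\}.$$
If the inequality fails at $\ba\in B$ and $x\in\Sigma_j$, then $\pi^\ba x\in S^j_\ba$.

By a packing argument, $S^j$ is empty or is an $(r,M)$-target with $M\lesssim r^\epsilon2^j$. The set $\Lambda_j=\Lambda(S^j,r^\eta)$ is Borel, and
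$$\mu(\Lambda_j\cap\Sigma_j)\le2^{-j}\int_{\Lambda_j}h_n\,d\mu\lesssim2^{-j}r^{-\epsilon/2}M\lesssim r^{\epsilon/2}.$$
For $x\in\Sigma_j\setminus\Lambda_j$, the inequality fails only on a set of $\ba\in B$ of measure less than $r^\eta$. Altogether it fails on a set of $(\Leb\times\mu)$-measure $\lesssim r+nr^{\epsilon/2}+r^\eta$. This is summable in $n$, so the Borel--Cantelli lemma and Fubini's theorem complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-measure}(iii)]
By Proposition \ref{pro-H} and Lemma \ref{lem-opt}, we may apply Proposition \ref{pro-transfer} with $\Phi=\Psi$ and $h_n=1/\Theta_n$. Combine its conclusion with \eqref{e-masslower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-measure}(ii)]
In view of (iii), assume $d\ge2$. Fix a rational $s\in(0,2)$ and $n_0\in\N$, and let
$$\Omega=\{x:\Theta_n(x)\le r_n^s\text{ for all }n\ge n_0\}.$$
By Lemma \ref{lem-opt}, $\mu(F\cap\Omega)\lesssim\rho^s\psi_\rho(F)$ for all non-empty closed $F$ and all $\rho=r_n$ with $n\ge n_0$. With a larger constant this holds for every $\rho>0$.

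Given $r>0$, take $\rho=\max\{r,\alpha_2(F)\}$. Then $\psi_\rho(F)=\max\{1,\alpha_1(F)/\rho\}$, and so
$$r^{-s}\mu(F\cap\Omega)\lesssim(\rho/r)^2\max\{1,\alpha_1(F)/\rho\}=\psi_r^{(2)}(F).$$
Summing over covers, we see that $h_n=r_n^{-s}\mathbf 1_\Omega$ satisfies the hypothesis of Proposition \ref{pro-transfer} for $\Phi=\Psi^{(2)}$. This family has the covering property by Theorem \ref{thm-cover}. Hence for almost every $\ba$, the lower local dimension is at least $s$ at $\mu$-a.e.~$x\in\Omega$. As $n_0$ varies, the sets $\Omega$ cover $\{x:S^*(\mu,x)>s\}$. Taking all rational $s$ proves (ii).
\end{proof}

\section{Hausdorff, packing and box-counting dimensions of projected sets}\label{S5}

We prove Theorem \ref{thm-set} one dimension at a time. The upper bounds for the Hausdorff and box-counting dimensions follow by summing Lemma \ref{lem-upper} over covers. Since $\pi^{t\ba}=t\pi^\ba$, it is enough to prove the lower bounds for $\ba\in B$.

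\subsection{Hausdorff dimension}

By Theorem \ref{thm-cover} and Proposition \ref{pro-H}, the lower bounds in parts (ii) and (iii) follow from the next result.

\begin{pro}\label{pro-haus}
Suppose that $\Psi^{(p)}$ has the covering property on $\Sigma$, and let $E$ be analytic. Then $\dH\pi^\ba(E)\ge\min\{p,\dim_\W E\}$ for almost every $\ba$.
\end{pro}

Define the {\it $s$-cost} of a family of pairs $(n,F)$, with $n\ge1$ and $F\in\F_n$, to be $\sum r_n^s\psi_{r_n}^{(p)}(F)$. Let $\V^s(E)$ be the infimum of the $s$-costs of families whose sets cover $E$. For $s\le p$ we have $\phi^s(F)\le r^s\psi_r^{(p)}(F)$, and therefore $\W^s\le\V^s$. The following lemma adapts the usual proof of capacitability; compare \cite[Appendix B]{BP}.

\begin{lem}\label{lem-compact}
If $E$ is analytic, $\V^t(E)>0$ and $0<s<t$, then $\V^s(K)>0$ for some compact $K\subset E$.
\end{lem}

\begin{proof}
We first show that if $E_i$ increases to $E'$ and $s'<s''$, then
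\begin{equation}\label{e-incr}
\V^{s''}(E')\le\sup_i\V^{s'}(E_i).
\end{equation}
Let $\gamma$ exceed the supremum, and choose covers $\mathcal U_i$ of $E_i$ of $s'$-cost less than $\gamma$. Each $\F_n$ is finite. So along a subsequence, for each $n$, the part of $\mathcal U_i$ at level $n$ is eventually constant. The limit family $\mathcal U$ has $s''$-cost at most $\gamma$.

For any $i$ and $n_0$, the points of $E_i$ missed by $\mathcal U$ are covered by the members of some $\mathcal U_{i'}$ at levels above $n_0$. These have $s''$-cost at most $\gamma r_{n_0}^{s''-s'}$. So the points of $E'$ missed by $\mathcal U$ form a $\V^{s''}$-null set, and \eqref{e-incr} follows.

Write $E=f(\N^\N)$ with $f$ continuous. Fix numbers $t>s_1>s_2>\dots>s$ and $0<\gamma<\V^t(E)$. By \eqref{e-incr} we can choose $k_1,k_2,\dots$ successively so that the sets $Z_j=\{\xi:\xi_i\le k_i\text{ for }i\le j\}$ satisfy $\V^{s_j}(f(Z_j))>\gamma$. The set $K=f(\bigcap_jZ_j)$ is compact, and a diagonal argument shows that every open set containing $K$ contains some $f(Z_j)$. Our covers consist of open sets, so $\V^s(K)\ge\gamma$.
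\end{proof}

\begin{proof}[Proof of Proposition \ref{pro-haus}]
Let $0<s'<s<\min\{p,\dim_\W E\}$. By Lemma \ref{lem-compact} there is a compact $K\subset E$ with $\V^s(K)>0$. Suppose that $Z=\{\ba\in B:\dH\pi^\ba(K)<s'\}$ has outer measure $c>0$. Let $\eta$ correspond to $\epsilon=(s-s')/2$ in Definition \ref{de-cover}. Take $n_0$ large, so that in particular $\sum_{n\ge n_0}r_n^\eta<c$.

For $\ba\in Z$, the set $\pi^\ba(K)$ has a finite cover by open balls with rational centres and radii in $\{r_n:n\ge n_0\}$, such that the $s'$-th powers of the radii sum to at most $1$. There are countably many such families of balls, and each covers $\pi^\ba(K)$ for an open set of $\ba$. So we can choose the covers in a Borel way on a Borel set $Z'$ with $Z\subset Z'\subset B$.

Let $S^n_\ba$ be the union of the chosen balls of radius $r_n$, and let it be empty for $\ba\notin Z'$. Then $S^n$ is an $(r_n,r_n^{-s'})$-target. For each $x\in K$ we have $\sum_{n\ge n_0}\Leb\{\ba:\pi^\ba x\in S^n_\ba\}\ge c$, so $x\in\Lambda(S^n,r_n^\eta)$ for some $n\ge n_0$. By \eqref{e-hat} and the covering property,
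$$\V^s(K)\lesssim\sum_{n\ge n_0}r_n^s\,\Psi_{r_n}^{(p)}(\Lambda(S^n,r_n^\eta))\le\sum_{n\ge n_0}r_n^\epsilon.$$
Letting $n_0\to\infty$ gives a contradiction. Hence $\dH\pi^\ba(E)\ge s'$ for almost every $\ba$, and the proposition follows.
\end{proof}

\subsection{Packing dimension}

As in \cite[Section 5]{FLM}, we pass through measures.

\begin{lem}\label{lem-lift}
Let $E$ be non-empty and analytic. For every $\ba$, the Hausdorff (respectively packing) dimension of $\pi^\ba(E)$ is the supremum of the upper Hausdorff (respectively packing) dimensions of $\pi^\ba_*\mu$, taken over $\mu\in\mathcal P(\Sigma)$ with $\operatorname{spt}\mu\subset E$.
\end{lem}

\begin{proof}
The supremum is clearly at most the dimension of $\pi^\ba(E)$. Conversely, the analytic set $\pi^\ba(E)$ supports probability measures $\zeta$ whose lower Hausdorff, or packing, dimension is arbitrarily close to that of the set; see \cite[Appendix B]{BP} and \cite[Lemma 5.5]{FLM}. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec}, $\zeta=\pi^\ba_*\mu'$ for some probability measure $\mu'$ carried by $E$. Let $\mu$ be the normalised restriction of $\mu'$ to a compact subset of $E$ of positive measure. Then $\pi^\ba_*\mu\ll\zeta$, so the dimension of $\pi^\ba_*\mu$ is at least the lower dimension of $\zeta$.
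\end{proof}

This lemma and Theorem \ref{thm-measure}(i) give $\dP\pi^\ba(E)\le D^*(E)$ for all $\ba$. Under (H), apply Theorem \ref{thm-measure}(iii) to a sequence of measures approaching the supremum $D^*(E)$. This gives equality for almost every $\ba$.

\subsection{Box-counting dimensions}

By Proposition \ref{pro-H}, the next result with $\Phi=\Psi$ completes the proof of Theorem \ref{thm-set}.

\begin{pro}\label{pro-box}
Suppose that $\Phi$ has the covering property on $\Sigma$, and let $E\subset\Sigma$ be non-empty. Then for almost every $\ba\in B$ and every $\epsilon>0$, we have $N_{r_n}(\pi^\ba E)\ge r_n^{2\epsilon}\Phi_{r_n}(E)$ for all large $n$.
\end{pro}

\begin{proof}
Fix $\epsilon$ and a corresponding $\eta$. For large $n$ put $r=r_n$, $M=r^{2\epsilon}\Phi_r(E)$ and $Z_n=\{\ba\in B:N_r(\pi^\ba\overline E)<M\}$. This set is closed. Suppose that $\Leb(Z_n)\ge r^\eta$. Then $M>1$, the set $S=\{(\ba,\pi^\ba x):\ba\in Z_n,\ x\in\overline E\}$ is an $(r,M)$-target, and $E\subset\Lambda(S,r^\eta)$. Hence $0<\Phi_r(E)\le r^\epsilon\Phi_r(E)$, which is absurd. So $\Leb(Z_n)<r_n^\eta$, and the Borel--Cantelli lemma applies. Finally, $N_r(\pi^\ba\overline E)=N_r(\pi^\ba E)$.
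\end{proof}

\section{The proofs of Theorems \ref{thm-sharp} and \ref{thm-kakeya}}\label{S6}

Both theorems use a single IFS in which every compact set of matrices can be realised.

\begin{ex}\label{ex}
Let $d\ge2$, $p=d^2$, $m=p+2$ and $\lambda=2^{-1/(2p)}$. The orthogonal matrices span the space of $d\times d$ matrices. Choose a basis $O_0=I,O_1,\dots,O_{p-1}$ among them, and put $O_p=I$. Define
$$T_1=T_2=\lambda I,\qquad T_{k+3}=\lambda O_k^{-1}O_{k+1}\quad(0\le k<p).$$
Let $X$ consist of those $x\in\Sigma$ with $x_{2(np+k)+1}\in\{1,2\}$ and $x_{2(np+k)+2}=k+3$ for all $n\ge0$ and $0\le k<p$. For $x\in X$ we have $T_{x|2(np+k)}=2^{-n}\lambda^{2k}O_k$. Hence
$$\pi^\ba x=c(\ba)+J(x)(a_2-a_1),\qquad J(x)=\sum_{k=0}^{p-1}\lambda^{2k}O_k\sum_{n\ge0}2^{-n}\big(x_{2(np+k)+1}-1\big),$$
where $c(\ba)$ does not depend on $x$. The inner sums range independently over $[0,2]$. So $J$ maps $X$ continuously onto a parallelepiped with non-empty interior.

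Consequently, for each compact set $L$ of $d\times d$ matrices there are a compact set $E\subset X$, a matrix $J_0$ and a number $\kappa>0$ with $J(E)=J_0+\kappa L$. Then
\begin{equation}\label{e-real}
\pi^\ba(E)\ \text{ is a translate of }\ \kappa\{Ah:A\in L\},\qquad h=a_2-a_1,
\end{equation}
and $\alpha_k(F)=\sqrt2\,\alpha_k(J(F))$ for all non-empty $F\subset E$.
\end{ex}

\begin{proof}[Proof of Theorem \ref{thm-sharp}]
For $u\in\R^3$ let $R_u$ be the map $h\mapsto u\times h$ on $\R^3$, extended by zero on the orthogonal complement of $\R^3$ in $\R^d$. Take a compact set $L_0\subset\R^3$ of Hausdorff dimension $s$ that carries a probability measure $\zeta$ with $\zeta(B(u,r))\lesssim r^s$. Let $E$ correspond to $L=\{R_u:u\in L_0\}$ in Example \ref{ex}, and let $\mu$ be a lift of $\zeta$ to $E$.

For each $h$, the vectors $R_uh$ lie in a two-dimensional plane. So $\dH\pi^\ba(E)\le2$ for every $\ba$, by \eqref{e-real}. Since $\phi^t(F)\le\alpha_1(F)^t$, covers of $L_0$ by balls show that $\dim_\W E\le s$.

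Let $F_0\subset L_0$ be closed, and let $\alpha_k$ be the widths of $\{R_u:u\in F_0\}$. The two largest singular values of $R_u$ both equal $|u|$, so $\alpha_1=\alpha_2=\operatorname{diam}F_0$. Let $V$ be a two-dimensional subspace realising $\alpha_3$, and choose a unit vector $e\in\R^3\cap V^\perp$. Then $|(u-u')\times e|\le\alpha_3$ for all $u,u'\in F_0$. So $F_0$ lies in a cylinder of radius $\alpha_3$ and length $\alpha_1$, and
$$\zeta(F_0)\lesssim\alpha_1\alpha_3^{s-1}\le\alpha_1\alpha_2\alpha_3^{s-2}.$$
It follows that $\mu(F)\lesssim\phi^s(F)$ for every non-empty closed $F\subset\Sigma$. Thus $\W^s(E)>0$, and $\dim_\W E=s$. Moreover $\phi^s\le r^s\psi_r$, so $\int\Theta_n\,d\mu\lesssim r_n^s$. By Markov's inequality and the Borel--Cantelli lemma, $S^*(\mu,x)\ge s$ for $\mu$-a.e.~$x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-kakeya}(i)]
By scaling, assume $\bb\in B$. We claim that $\Phi_r(F)=N_r(\pi^\bb F)$ has the covering property. Let $S$ be an $(r,M)$-target, with $S_\ba=\emptyset$ for $\ba\notin B$, and let $\Lambda=\Lambda(S,r^\eta)$. Choose points $x^1,\dots,x^N\in\Lambda$, with $N\gtrsim\Phi_r(\Lambda)$, whose images under $\pi^\bb$ are $C_0r$-separated for a large constant $C_0$. For $\mathbf c\in2B$ put
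$$I_j(\mathbf c)=\{t\in[0,1]:\ \pi^{\mathbf c}x^j+t\pi^\bb x^j\in S_{\mathbf c+t\bb}\}.$$
By Fubini's theorem, $\int_{2B}|I_j(\mathbf c)|\,d\mathbf c\ge r^\eta$ for each $j$. So for some $\mathbf c$, there are $\gtrsim r^\eta N$ indices $j$ with $|I_j(\mathbf c)|\gtrsim r^\eta$.

From the corresponding segments $t\mapsto(t,\pi^{\mathbf c}x^j+t\pi^\bb x^j)$, form $r$-tubes and sets $Y(T)$ as in the proof of Lemma \ref{lem-plank}, using a contraction that depends only on $\alpha_+$. The directions are $r$-separated, $|Y(T)|\gtrsim r^\eta|T|$, and $|\bigcup Y(T)|\lesssim Mr^d$. If $\eta$ is small enough in terms of $\epsilon$, then $({\rm K}_d)$ gives $r^{\eta+\epsilon/2}N\lesssim M$. This proves the claim.

By \eqref{e-inverse}, Proposition \ref{pro-transfer} applies to $h_n(x)=\mu^\bb(x,r_n)^{-1}$. This gives the inequalities for local dimensions. Those for the Hausdorff and packing dimensions of sets then follow from Lemma \ref{lem-lift}. Those for the box-counting dimensions follow from Proposition \ref{pro-box}.
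\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-kakeya}(ii)]
By \cite[Theorem 1.1]{KM}, it suffices to treat a compact set $K\subset\R\times\R^d$ containing a unit segment in every direction. For an interval $I$ with rational endpoints and $R\in\N$, the set
$$\{(u,v):\ |u|,|v|\le R,\ (t,u+tv)\in K\text{ for all }t\in I\}$$
is compact. Every $v\in\R^d$ occurs in one of these countably many sets. So for one of them, say $L_0$, the vectors $v$ that occur form a set of positive measure.

Let $L$ consist of the matrices with columns $u,v,0,\dots,0$, where $(u,v)\in L_0$, and take $E$ as in Example \ref{ex}. If $b_2-b_1=(0,1,0,\dots,0)$, then $\dH\pi^\bb(E)=d$ by \eqref{e-real}. By hypothesis, $\{h_1u+h_2v:(u,v)\in L_0\}$ has dimension $d$ for almost every $(h_1,h_2)$. Hence $\{u+tv:(u,v)\in L_0\}$ has dimension $d$ for almost every $t$. For $t\in I$ this set lies in the section of $K$ at height $t$. The slicing inequality \cite[Theorem 7.7]{Mat} now gives $\dH K=d+1$.
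\end{proof}

\section{Final remarks and questions}\label{S7}

For $d\ge3$ the maximality property remains open in general, and by Theorem \ref{thm-sharp} an almost sure value above $2$ would need a different formula. The first case may be within reach. A recent preprint \cite{OAI} asserts that Kakeya sets in $\R^4$ have full Hausdorff dimension. Its main theorem concerns whole segments, whereas $({\rm K}_3)$ concerns large subsets of tubes. We do not know how to deduce the second statement from the first; compare the discussion in \cite[Section 1.1]{KM}. We have not used that preprint.

The similarities in Example \ref{ex} have ratio close to $1$. It would be interesting to know whether, for each $d\ge3$, the formulas of Theorems \ref{thm-measure} and \ref{thm-set} hold in full for all norms below some threshold larger than $1/2$.

Finally, one conclusion of \cite[Theorem 1.4]{FLM} has not been extended here, namely that $\pi^\ba(E)$ has positive Lebesgue measure in the supercritical case. Our argument loses a factor $r^{-o(1)}$ and cannot detect this. A natural question is the following. Suppose that $d=2$, and that $\mu(F)\le C(\alpha_1(F)\alpha_2(F))^{1+\epsilon}$ for some $C,\epsilon>0$ and all closed $F\subset\Sigma$. Is $\pi^\ba_*\mu$ absolutely continuous for almost every $\ba$?

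\end{document}
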